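\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title{Operators with a prescribed lattice of invariant subspaces and the generalized backward shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every lattice with at least two elements that admits a compact metrizable topology with closed order is shown to be isomorphic to the lattice of all closed invariant subspaces of a quasinilpotent operator on a separable Hilbert space. In particular, every finite lattice is a lattice of invariant subspaces, and the order types of unicellular operators are exactly those of the closed subsets of $[0,1]$. The operator can be taken to be any given generalized backward shift, acting in a suitable Hilbert space of holomorphic functions.

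\medskip
{\bf Keywords:} invariant subspace, attainable lattice, unicellular operator, backward shift
\end{abstract}

\section*{Introduction}

Let $g_0$ be holomorphic in a domain $\Omega\ni0$, with $g_0(0)=1$. The generalized backward shift is the operator
$D_{0,g_0}(f)(z):=\frac{f(z)-g_0(z)f(0)}{z}$.
For a continuous linear operator $T$, denote by $\Lat T$ the lattice of all its closed invariant subspaces. The operator is called unicellular if $\Lat T$ is a chain. O.~A.~Ivanova, S.~N.~Melikhov and Yu.~N.~Melikhov \cite{IMM} found $\Lat D_{0,g_0}$ in the Fr\'echet space $H(\Omega)$ of all holomorphic functions on a simply connected domain. If $g_0$ has no zeros, it is the lattice of finite divisors on $\overline{\mathbb C}\setminus\Omega$ with a greatest element added. If, moreover, $\Omega=\mathbb C$, it is the chain $\omega+1$.

This paper is concerned with the inverse question for Hilbert spaces: which lattices can occur? An abstract lattice is called \emph{attainable} if it is isomorphic to $\Lat T$ for a bounded operator $T$ on a separable complex Hilbert space. The problem of finding the attainable lattices goes back to P.~Halmos and P.~Rosenthal (see \cite{Ros} and \cite[Ch.~4]{RR}). Whether the two-element chain occurs in infinite dimensions is the invariant subspace problem.

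Most of the known results concern chains. The Volterra operator has the lattice $[0,1]$, and Donoghue's weighted shifts have the lattice $\omega+1$ or its dual \cite{Don}. Further order types were obtained by P.~Rosenthal \cite{Ros}, by K.~Harrison and W.~Longstaff \cite{HL} ($\omega+\omega+1$), and by Y.~Domar \cite{Dom} ($1+\omega^*+\omega+1$). J.~Barr\'{\i}a and K.~Davidson \cite{BD} showed how to adjoin a countable ordinal at the bottom of the known chains and a reversed one at the top.

Much less is known about finite lattices. In a finite-dimensional space a finite $\Lat T$ is a product of chains \cite{BF}. In an infinite-dimensional space a finite $\Lat T$ yields an operator without nontrivial invariant subspaces. Such an operator on Hilbert space was constructed only in 2026, in a preprint by Claude (Anthropic). We know this construction from the paper of C.~Badea \cite{Bad}, where the four-element Boolean lattice is also attained by a quasinilpotent operator. We know of no earlier realization of a finite non-distributive lattice.

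The main results are Theorems \ref{MAIN}--\ref{CHAIN}. Theorem \ref{MAIN} states that every compact lattice (Definition \ref{COMPACT}) is attained, together with its topology, by a quasinilpotent operator. This characterizes the lattices $\Lat T$ that are compact in the strong operator topology. In particular, \emph{every finite lattice is attainable}. By Theorem \ref{SHIFT}, each operator $D_{0,g_0}$ attains all compact lattices when the Hilbert space of functions is varied. Theorem \ref{CHAIN} gives \emph{all order types of unicellular operators}. Non-compact lattices $\Lat T$, such as that of the zero operator in infinite dimensions, are not treated here.

The operator is obtained as a limit of nilpotent matrices. The scheme of passing to the limit is taken from the counterexample just mentioned, as presented in \cite[\S\,2]{Bad}. Each space is embedded diagonally in a sum of copies of itself, polynomials in the next matrix act almost independently in these copies, and arbitrary vectors are handled by averaging over the copies. Everything needed from that scheme is proved below.

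Three further devices are used to prescribe the lattice. The first is a randomized increasing retraction of a finite Boolean lattice onto a neighbourhood of the given lattice. The second imitates any increasing family of subspaces by the partial sums of one direct sum. It is a metric version of the secret sharing scheme of M.~Ito, A.~Saito and T.~Nishizeki \cite{ISN}. The third is to separate the eigenvalues of a matrix and then return them to the origin by adjoining a self-adjoint summand. It rests on the known approximation of positive matrices by nilpotent ones (see D.~Herrero \cite{Her}).

\section{Preliminaries. Auxiliary statements}

All Hilbert spaces are complex and separable. The orthogonal projection onto a closed subspace $X$ is denoted by $P(X)$, and the identity operator by $1$. The sign $\oplus$ is reserved for orthogonal sums. We give $\Lat T$ the topology of strong convergence of the projections. For a finite set $S$, the symbol $\#S$ is its cardinality and $\E_s$ is the arithmetic mean over $s\in S$. ``Increasing'' means order-preserving.

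\begin{definition}\label{COMPACT}
A \emph{compact lattice} is a lattice $L$ with at least two elements, equipped with a compact metrizable topology in which the set $\{(\lambda,\mu)\,|\,\lambda\le\mu\}$ is closed. The operations $\vee$ and $\wedge$ are not required to be continuous.
\end{definition}

We use the following result of L.~Nachbin \cite[Ch.~I]{Nac}.

\begin{theorem}\label{NACHBIN}
Let $X$ be a compact Hausdorff space with a closed partial order. If $\lambda\not\le\mu$, there is a continuous increasing function $h:X\to[0,1]$ with $h(\lambda)=1$ and $h(\mu)=0$.
\end{theorem}

Until the end of \S\,1 a compact lattice $L$ is fixed.

\begin{remark}\label{CUBE}
1) The sets $\{\lambda\,|\,\lambda\ge x\}$ and $\{\lambda\,|\,\lambda\le y\}$ are closed. By the finite intersection property, $L$ has a least element and a greatest element $\top$. For the same reason, if $X,Y\subset L$ are nonempty and $x\le y$ for all $x\in X$, $y\in Y$, then some $\lambda\in L$ satisfies $x\le\lambda\le y$ for all such $x,y$.

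2) Let $\mathcal C:=\prod_{k\ge1}[0,2^{-k}]$, with the coordinatewise order and the metric $|x-y|:=\sup_k|x_k-y_k|$. By the Lindel\"of property, there is a sequence of functions $h_k$ as in Theorem \ref{NACHBIN} such that $\lambda\not\le\mu$ implies $h_k(\lambda)>h_k(\mu)$ for some $k$. The map $\lambda\mapsto(2^{-k}h_k(\lambda))_k$ is a topological and order embedding, and it sends the least element to $0$. So we assume that $0\in L\subset\mathcal C$.
\end{remark}

Below, $\sup$ and $\inf$ of subsets of $\mathcal C$ are taken \emph{coordinatewise}, and $\sup\emptyset:=0$. The relation $x\le y+\eps$ means that $x_k\le y_k+\eps$ for all $k$.

\subsection{Finite approximations of a compact lattice}

\begin{lemma}\label{CUT}
For every $\eta>0$ there is $\eta'\in(0,\eta)$ with the following property. If $X,Y\subset L$ are nonempty and $x\le y+\eta'$ for all $x\in X$, $y\in Y$, then there is $\lambda\in L$ such that $x\le\lambda+\eta$ and $\lambda\le y+\eta$ for all $x\in X$, $y\in Y$.
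\end{lemma}

\begin{proof}
Suppose that $X_m,Y_m$ are counterexamples for $\eta'=1/m$, $m\to\infty$. We may assume that these sets are closed and converge in the Hausdorff metric to $X$ and $Y$. Then $x\le y$ for all $x\in X$, $y\in Y$. The element $\lambda$ from Remark \ref{CUBE},\,1) satisfies the required inequalities for $X_m,Y_m$ when $m$ is large, a contradiction.
\end{proof}

\begin{definition}
Let $0<\eps<|\top|/2$. A \emph{grid of mesh $\eps$} is a finite subset $I$ of $\{\lambda\in L\,|\,|\lambda|>2\eps\}$ such that every point of the latter set is within $\eps$ of a point of $I$. For $x\in\mathcal C$ and $\theta\in[\eps,2\eps]$ put
$$I(x,\theta):=\{y\in I\,|\,y\le x+\theta\}.$$
\end{definition}

Grids exist by total boundedness, and they are nonempty. The set $I(x,\theta)$ increases with $x$, and
\begin{equation}\label{GRID}
I(0,\theta)=\emptyset,\qquad I(\top,\theta)=I,\qquad |\sup I(\lambda,\theta)-\lambda|\le2\eps\quad(\lambda\in L).
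\end{equation}
To check the last relation, note that $\sup I(\lambda,\theta)\le\lambda+2\eps$, and that either $|\lambda|\le2\eps$ or $I(\lambda,\theta)$ contains a point within $\eps$ of $\lambda$.

A map $\varphi:2^{I'}\to2^I$ will be called \emph{admissible} if it is increasing, $\varphi(\emptyset)=\emptyset$ and $\varphi(I')=I$.

\begin{lemma}\label{ROUND}
Let $I$ be a grid of mesh $\eps$, and let $0<\delta<1$. There exist a finite set $\Theta\subset[\eps,2\eps]$, numbers $\eta>0$ and $l\in\mathbb N$, a grid $I'$ of mesh $\eps'\le\eps/2$, and admissible maps $\varphi_{i,\theta}:2^{I'}\to2^I$ $(1\le i\le l$, $\theta\in\Theta)$ with the properties below. Here ``for most $\theta$'' means ``for all $\theta\in\Theta$ with at most $\delta^2\#\Theta$ exceptions''.
\begin{itemize}
\item[(i)] If $x,x'\in\mathcal C$ and $|x-x'|\le\eta$, then $I(x,\theta)=I(x',\theta)$ for most $\theta$.
\item[(ii)] If $\lambda\in L$, $\theta'\in[\eps',2\eps']$ and $1\le i\le l$, then $\varphi_{i,\theta}(I'(\lambda,\theta'))=I(\lambda,\theta)$ for most $\theta$.
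\item[(iii)] Let $J\subset I'$. For at least $l/2$ indices $i$ there is $\lambda\in L$ such that $\varphi_{i,\theta}(J)=I(\lambda,\theta)$ for most $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\Theta$ with $\#\Theta\ge\#I/\delta^2$. Let $\eta\in(0,\eps)$ be smaller than all distances between distinct points of $\Theta$.

(i): A point $y\in I$ lies in exactly one of the sets $I(x,\theta)$, $I(x',\theta)$ only if $\theta$ is between $\sup_k(y_k-x_k)$ and $\sup_k(y_k-x'_k)$. These numbers differ by at most $\eta$. So each $y$ produces at most one exceptional $\theta$.

We now define the maps. Fix $l\ge2/\eta$ and put $\eta_0:=\eta/2$. For $1\le i\le l$ let $\eta_i<\eta_{i-1}$ be the number that Lemma \ref{CUT} assigns to $\eta_{i-1}$. Let $I'$ be a grid of mesh $\eps'\le\eta_l/2$. For $J\subset I'$ and $0\le i\le l$ put
$$Y_i(J):=\{\lambda\in L\,|\,\sup J\le\lambda+\eta_i\},\qquad x^i(J):=\inf Y_i(J).$$
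The set $Y_i(J)$ contains $\top$. The point $x^i(J)\in\mathcal C$ increases both with $J$ and with $i$. Define
$$\varphi_{i,\theta}(J):=I(x^i(J),\theta).$$
These maps are increasing, and $\varphi_{i,\theta}(\emptyset)=\emptyset$ because $x^i(\emptyset)=0$.

(ii): Let $J=I'(\lambda,\theta')$. By (\ref{GRID}), $\lambda\in Y_i(J)$, so $x^i(J)\le\lambda$. On the other hand,
$$\lambda\le\sup J+2\eps'\le x^i(J)+\eta_i+2\eps'\le x^i(J)+\eta.$$
Now apply (i). For $\lambda=\top$ the last inequality also gives $\varphi_{i,\theta}(I')=I$ for all $\theta$, since $\eta<\eps$. Thus the maps are admissible.

(iii): Write $x^i=x^i(J)$. Each coordinate increases with $i$, so
$$\sum_{i=1}^l|x^i-x^{i-1}|\le\sum_{k\ge1}(x^l_k-x^0_k)\le1.$$
Hence $|x^i-x^{i-1}|\le\eta$ for at least $l/2$ indices $i$. For such an $i$ apply Lemma \ref{CUT} to $X=J\cup\{0\}$ and $Y=Y_i(J)$. We obtain $\lambda\in L$ with $\sup J\le\lambda+\eta_{i-1}$ and $\lambda\le x^i+\eta_{i-1}$. The first inequality says that $\lambda\in Y_{i-1}(J)$, whence $x^i\le x^{i-1}+\eta\le\lambda+\eta$. So $|\lambda-x^i|\le\eta$, and (i) applies.
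\end{proof}

\subsection{Direct sums imitating a family of subspaces}

If a space is the direct sum, not necessarily orthogonal, of subspaces $\Gamma_k$, we write $\Gamma_J:=\sum_{k\in J}\Gamma_k$.

\begin{lemma}\label{SHARE}
Let $K\ne\{0\}$ be a finite-dimensional Hilbert space with a second Hilbert norm $\|\cdot\|_*$, and let $\delta>0$. Let $I'$ be a finite set and $(F_J)_{J\subset I'}$ an increasing family of subspaces with $F_\emptyset=\{0\}$, $F_{I'}=K$. Denote by $\mathcal A$ the algebra of operators on $K$ leaving all $F_J$ invariant.

Then there exist a finite-dimensional Hilbert space $\Gamma=K\oplus R$, a decomposition of $\Gamma$ into a direct sum of nonzero subspaces $\Gamma_k$, $k\in I'$, and a unital homomorphism $A\mapsto A^R$ from $\mathcal A$ to the operators on $R$, such that:
\begin{itemize}
\item[(i)] for $A\in\mathcal A$, every $\Gamma_k$ is invariant under $A\oplus A^R$, and $\|A^R\|\le\|A\|_*$;
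\item[(ii)] $\|P(\Gamma_J)v-P(F_J)v\|\le\delta\|v\|$ for all $v\in K$ and $J\subset I'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the space of all families $f=(f_{B,k})$, where $k\in B\subset I'$ and $f_{B,k}\in F_B$. Let $\Gamma_k$ consist of the families with $f_{B,k'}=0$ for all $k'\ne k$. For nonempty $B$ denote by $\bar f_B$ the mean of the vectors $f_{B,k}$, $k\in B$, and put $\pi f:=\sum_{B\ne\emptyset}\bar f_B$. For $h>0$ define a Hilbert norm on $\Gamma$ by
$$\|f\|^2:=\|\pi f\|^2+h^2\sum_{B\ne\emptyset,\,I'}\|\bar f_B\|_*^2+h^{-2}\sum_{B}\sum_{k\in B}\|f_{B,k}-\bar f_B\|_*^2 .$$
Identify $v\in K$ with the family in which $f_{I',k}=v$ for all $k$ and the other entries are zero. This embedding is isometric, and $\pi$ is the orthogonal projection onto $K$. Put $R:=\ker\pi$.

(i): Let $A\in\mathcal A$ act on families entry by entry. This action preserves each $\Gamma_k$, commutes with $\pi$ and equals $A$ on $K$. On $R$ the first term of the norm vanishes, so the restriction $A^R$ has norm at most $\|A\|_*$.

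(ii): The cases $J=\emptyset$ and $J=I'$ are trivial, and we exclude them. Take $c$ with $c^{-1}\|v\|\le\|v\|_*\le c\|v\|$ on $K$.

Let $v\in F_J$. The family $f$ with $f_{J,k}=v$ for $k\in J$ and all other entries zero lies in $\Gamma_J$, and $\|f-v\|=h\|v\|_*$. So $\|P(\Gamma_J)v-v\|\le ch\|v\|$.

Next let $f\in\Gamma_J$. If $B\subset J$, then $\bar f_B\in F_J$. Otherwise $f_{B,k}=0$ for some $k\in B$, whence $\|\bar f_B\|_*\le h\|f\|$. Thus $\dist(\pi f,F_J)\le2^{\#I'}ch\|f\|$. Since $\langle f,v\rangle=\langle\pi f,v\rangle$ for $v\in K$, we get $\|P(\Gamma_J)v\|\le2^{\#I'}ch\|v\|$ for $v\in K\ominus F_J$. It remains to take $h$ small.
\end{proof}

\subsection{Approximation by nilpotent matrices}

\begin{lemma}\label{NILP}
Let $x$ be an operator on a finite-dimensional Hilbert space $X$ with spectrum in $[0,r]$, and let $\tau>0$. There exist a finite-dimensional Hilbert space $E$, a self-adjoint operator $\Delta$ on $E$ with $0\le\Delta\le r$, and a nilpotent operator $y$ on $X\oplus E$ such that $\|y-x\oplus\Delta\|\le\tau$.
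\end{lemma}

\begin{proof}
Let $Z$ be the $m\times m$ matrix with entries $1/(p-q)$ for $p>q$ and $0$ for $p\le q$. It is nilpotent, and it is the Toeplitz matrix of the function $-\log(1-e^{it})$. The real part of this function is at least $-\log2$, and its imaginary part has modulus at most $\pi/2$. Hence ${\rm Re}\,Z\ge-\log2$ and $\|{\rm Im}\,Z\|\le\pi/2$. At the unit vector with equal coordinates the quadratic form of $Z$ equals $\sum_{k=1}^{m-1}(1/k-1/m)$. Therefore $c_m:=\|{\rm Re}\,Z+\log2\|\to\infty$ as $m\to\infty$.

Put $N:=Z/c_m$ and $B:=({\rm Re}\,Z+\log2)/c_m$. Then $0\le B\le1$, $\|N-B\|\le3/c_m$, and $Be=e$ for some unit vector $e$.

Write $x=d+u$, where $d$ is diagonal and $u$ is strictly upper triangular in some orthonormal basis. Then $0\le d\le r$. In $X\otimes\mathbb C^m$ identify $X$ with $X\otimes e$, and put $E:=X\otimes e^\perp$. The operator $d\otimes B+u\otimes P(\mathbb Ce)$ has the form $x\oplus\Delta$ with $0\le\Delta\le r$. The operator $y:=d\otimes N+u\otimes P(\mathbb Ce)$ is block triangular with nilpotent diagonal blocks, so it is nilpotent. Finally, $\|y-x\oplus\Delta\|\le3r/c_m\le\tau$ for large $m$.
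\end{proof}

\subsection{Blocks and their extension}

\begin{definition}
A \emph{block} over a finite nonempty set $I$ consists of a finite-dimensional Hilbert space $K$, a decomposition of $K$ into a direct sum of nonzero subspaces $G_k$, $k\in I$, and a nilpotent operator $n$ on $K$ that leaves each $G_k$ invariant and is cyclic on it. Put $P_J:=P(G_J)$ for $J\subset I$. The \emph{algebra of the block}, $\RR$, consists of the operators that act on each $G_k$ as $a_k(n)$, where the $a_k$ are arbitrary polynomials with $a_k(0)=0$.
\end{definition}

Suppose that a Hilbert space $K'$ contains an orthogonal sum $K^S$ of copies of $K$, indexed by a finite set $S$. Following \cite{Bad}, we call these copies \emph{slots}. For $v\in K'$ let $v_s\in K$ be the orthogonal projection of $v$ onto slot $s$. For operators $A_s$ on $K$, let $[A_s]$ be the operator on $K'$ equal to $A_s$ in slot $s$ and to zero on $K'\ominus K^S$. If all $A_s$ equal $A$, we write $[A]$.

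\begin{lemma}\label{STEP}
Let a block $(K,(G_k),n)$ over $I$ with algebra $\RR$ be given. Let $I'$ and $\Sigma$ be finite nonempty sets, let $\varphi_\sigma:2^{I'}\to2^I$, $\sigma\in\Sigma$, be admissible maps, and let $\delta>0$. Put $S:=\Sigma\times\{-,+\}$ and $\varphi_{(\sigma,\pm)}:=\varphi_\sigma$.

Then there is a block $(K',(G'_k),n')$ over $I'$, with projections $P'_J$ and algebra $\RR'$, such that $K'=K^-\oplus K^+\supset K^S$, the slots $(\sigma,\pm)$ lie in $K^\pm$, and the following holds.
\begin{itemize}
\item[(i)] $\|n'-[n]\|\le\delta$.
\item[(ii)] $\|P'_Jv-[P_{\varphi_s(J)}]v\|\le\delta\|v\|$ for all $J\subset I'$ and $v\in K^S$.
\item[(iii)] For any $A_s\in\RR$ with $\|A_s\|\le1$, $s\in S$, there is a polynomial $q$ with $q(0)=0$ and $\|q(n')-[A_s]\|\le\delta$.
\item[(iv)] Let $V,W\subset K'$ and $\langle Av,w\rangle=0$ for all $A\in\RR'$, $v\in V$, $w\in W$. Then there is $J\subset I'$ such that $v^-\in G'_J$ and $w^+\perp G'_J$ for all $v\in V$, $w\in W$. Here $v^\pm:=P(K^\pm)v$.
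\end{itemize}
\end{lemma}

\begin{proof}
Put $\gamma:=\delta/2$.

\emph{Step 1: separation of eigenvalues.} Let $e_k$ be a cyclic vector of $n$ in $G_k$. For $h>0$ let $\|\cdot\|_*$ be the Hilbert norm on $K$ in which the vectors $h^{-i}n^ie_k$, $k\in I$, $0\le i<\dim G_k$, are orthonormal. In this norm the $G_k$ are orthogonal and $\|n\|_*\le h$. So $\|A\|_*\to0$ as $h\to0$ for each $A\in\RR$. Since $\RR$ is finite-dimensional, we can fix $h\le\gamma/2$ such that
\begin{equation}\label{SMALL}
\|A\|_*\le\gamma\|A\|,\qquad A\in\RR.
\end{equation}
Choose pairwise distinct numbers $z_{s,k}\in(0,r]$, $s\in S$, $k\in I$, and let $x_s$ act on $G_k$ as $n+z_{s,k}$. We take $r\le\gamma/2$ so small that
\begin{equation}\label{XS}
\|x_s-n\|\le\gamma,\qquad\|x_s\|_*\le\gamma.
\end{equation}

\emph{Step 2: polynomials.} Let $d:=\dim K$ and $g(z):=z\prod_{s,k}(z-z_{s,k})^d$. Then $g(x_s)=0$ for all $s$. Let $\mathbf A=(A_s)\in\RR^S$. On $G_k$ we have $A_s=a_{s,k}(n)$ for a unique polynomial $a_{s,k}$ of degree less than $\dim G_k$, and $a_{s,k}(0)=0$. Let $p_{\mathbf A}$ be the polynomial of degree less than $\deg g$ such that $p_{\mathbf A}(0)=0$ and
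$$p_{\mathbf A}(z)\equiv a_{s,k}(z-z_{s,k})\pmod{(z-z_{s,k})^d}\quad\text{for all }s,k.$$
It depends linearly on $\mathbf A$, vanishes at all zeros of $g$, and satisfies $p_{\mathbf A}(x_s)=A_s$.

From now on $\mathbf A$ ranges over the families with all $\|A_s\|\le1$. The function $\max_{\mathbf A}|p_{\mathbf A}|$ is continuous and vanishes at the zeros of $g$. Take $c>0$ with $cg^2\le1$ on $[0,r]$. For a sufficiently large $m$, independent of $\mathbf A$, the polynomials $q_{\mathbf A}:=(1-cg^2)^mp_{\mathbf A}$ satisfy
\begin{equation}\label{QA}
q_{\mathbf A}(0)=0,\qquad q_{\mathbf A}(x_s)=A_s,\qquad\max_{[0,r]}|q_{\mathbf A}|\le\gamma.
\end{equation}
Their degrees and coefficients are bounded. Hence there is $\tau\in(0,\gamma]$ such that, for all $\mathbf A$ and for operators $X,Y$ on any Hilbert space,
\begin{equation}\label{TAU}
\|q_{\mathbf A}(X)-q_{\mathbf A}(Y)\|\le\gamma\quad\text{if}\quad\|Y\|\le\|n\|+\gamma,\ \ \|X-Y\|\le\tau.
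\end{equation}

\emph{Step 3: the new direct sum.} For each $s\in S$ apply Lemma \ref{SHARE} to the family $F_J:=G_{\varphi_s(J)}$. Its members are invariant under $x_s$ and $\RR$. We obtain spaces $\Gamma^s=K\oplus R_s$ with summands $\Gamma^s_k$, $k\in I'$. Put
$$\Gamma:=\bigoplus_{s\in S}\Gamma^s,\qquad x:=\bigoplus_{s\in S}(x_s\oplus x_s^{R_s}),\qquad\Gamma_k^\pm:=\bigoplus_{\sigma\in\Sigma}\Gamma_k^{(\sigma,\pm)}.$$
The space $\Gamma$ is the direct sum of the $x$-invariant subspaces $\Gamma_k^\pm$. Let $C$ be the sum of the norms of the idempotents of this decomposition.

Since $g(x)=0$, the spectrum of $x$ lies in $[0,r]$. Apply Lemma \ref{NILP} to each restriction $x|\Gamma_k^\pm$, with accuracy $\tau/(2C)$. This gives spaces $E_k^\pm$, operators $\Delta_k^\pm$ on them, and nilpotent operators $y_k^\pm$ on $G_k^\pm:=\Gamma_k^\pm\oplus E_k^\pm$. Put
$$K':=\Gamma\oplus\bigoplus_{k,\pm}E_k^\pm,\qquad\widetilde x:=x\oplus\bigoplus_{k,\pm}\Delta_k^\pm,$$
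$$K^\pm:=\sum_kG_k^\pm=\bigoplus_\sigma\Gamma^{(\sigma,\pm)}\oplus\bigoplus_kE_k^\pm,\qquad G'_k:=G_k^-\oplus G_k^+.$$
From (\ref{SMALL})--(\ref{QA}) and Lemma \ref{SHARE}\,(i) we get
\begin{equation}\label{XT}
\|\widetilde x-[n]\|\le\gamma,\qquad\|q_{\mathbf A}(\widetilde x)-[A_s]\|\le\gamma.
\end{equation}
The space $K'$ is the direct sum of the $G_k^\pm$. The spaces $E_k^\pm$ were added orthogonally, so the norms of the idempotents have not changed. Thus the operator $y$ that acts as $y_k^\pm$ on each $G_k^\pm$ satisfies $\|y-\widetilde x\|\le\tau/2$.

\emph{Step 4: the operator $n'$.} In each $G'_k$ choose a basis $f_1,f_2,\dots$ that begins with a basis of $G_k^+$ and in which the matrix of $y$ is strictly upper triangular. Change the entries just above the diagonal so that all of them become nonzero. If the changes are small enough, the resulting operator $n'$ satisfies $\|n'-\widetilde x\|\le\tau$. It is nilpotent and is cyclic on each $G'_k$. So we have a block over $I'$.

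Assertions (i) and (iii) follow from (\ref{TAU}) and (\ref{XT}). Assertion (ii) follows from Lemma \ref{SHARE}\,(ii), because
$$G'_J=\bigoplus_{s\in S}\Gamma^s_J\oplus\bigoplus_{k\in J}(E_k^-\oplus E_k^+).$$

(iv): Write $v=\sum_kv(k)$ with $v(k)\in G'_k$. Let $J$ be the set of those $k$ for which $v(k)\notin G_k^+$ for some $v\in V$. Then $v^-\in G_J^-\subset G'_J$ for every $v\in V$.

Let $k\in J$, and take $v\in V$ with $v(k)\notin G_k^+$. The last nonzero coordinate of $v(k)$ in the basis of Step 4 has an index $i>\dim G_k^+$. The vectors $n'v(k),\dots,(n')^{i-1}v(k)$ span the same space as $f_1,\dots,f_{i-1}$, and they belong to $\RR'v$. Hence $G_k^+\subset\RR'v$. It follows that every $w\in W$ is orthogonal to $G_J^+$, and therefore so is $w^+$. Since also $w^+\perp K^-$, we have $w^+\perp G'_J$.
\end{proof}

\subsection{The limit operator}

We construct by induction grids $I_j$ of mesh $\eps_j$ and blocks $(K_j,(G^j_k),n_j)$ over them, with projections $P^j_J$ and algebras $\RR_j$. Begin with any grid $I_1$, the space $K_1=\mathbb C^{I_1}$, its coordinate axes and $n_1=0$. Put $\delta_0:=1$.

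Suppose that the $j$th block has been constructed. Let $d_j$ be the least positive integer with $n_j^{d_j}=0$. Let $\mathcal P_j$ be the set of polynomials $q$ with $q(0)=0$, $\deg q<d_j$ and $\|q(n_j)\|\le1$. This set is compact. For $v,w\in K_j$ put
$$\Phi_j(v,w):=\max_{A\in\RR_j,\ \|A\|\le1}|\langle Av,w\rangle|,\qquad\Psi_j(v,w):=\max_{q\in\mathcal P_j}|\langle q(n_j)v,w\rangle|.$$
Then $\Psi_j\le\Phi_j$. Choose $\delta_j\in(0,\delta_{j-1}/2]$ so small that the following conditions hold.
\begin{itemize}
\item[(a)] If $X,Y$ are Hilbert space operators with $\|Y\|\le\|n_j\|$ and $\|X-Y\|\le2\delta_j$, then $\|X^{d_j}-Y^{d_j}\|\le j^{-d_j}$, and $\|q(X)-q(Y)\|\le1/j$ for all $q\in\mathcal P_j$.
\item[(b)] $\dist(a,G^j_{I_j\setminus\{k\}})>8\delta_j$ for every $k\in I_j$ and every unit vector $a\in G^j_k$.
\item[(c)] Every unit vector of $K_j$ is within $1/j$ of a unit vector $b\in K_j$ such that $\|P^j_{\{k\}}b\|>4\delta_j$ for all $k\in I_j$.
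\item[(d)] (For $j\ge2$.) Let $v_1,\dots,v_j,w_1,\dots,w_j\in K_j$ have norms at most $2$, and let $\Phi_j(v_p,w_{p'})\le15j^2\delta_j$ for all $p,p'$. Then there is $J\subset I_j$ such that
$$\|(1-P^j_J)v_p^-\|<1/j,\qquad\|P^j_Jw_p^+\|<1/j\qquad(1\le p\le j).$$
\end{itemize}
Conditions (a) and (b) clearly hold for all small $\delta_j$. For (c), take a finite $1/j$-net of the unit sphere that avoids the proper subspaces $K_j\ominus G^j_k$. In (d) the signs refer to the decomposition of $K_j$ obtained at the preceding step. If (d) failed for arbitrarily small $\delta_j$, compactness would give vectors with all $\Phi_j(v_p,w_{p'})=0$ for which no $J$ satisfies the inequalities. This contradicts Lemma \ref{STEP}\,(iv).

Now apply Lemma \ref{ROUND} to $I_j$ and $\delta_j$. It gives $\Theta_j$, $l_j$, a grid $I_{j+1}$ and admissible maps $\varphi^j_\sigma$, where $\sigma=(i,\theta)\in\Sigma_j:=\{1,\dots,l_j\}\times\Theta_j$. Lemma \ref{STEP}, applied to these maps and $\delta_j$, gives the next block. Its slots are indexed by $S_j:=\Sigma_j\times\{-,+\}$. This completes the induction.

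Identify $a\in K_j$ with the vector of $K_j^{S_j}\subset K_{j+1}$ all of whose components equal $a/\sqrt{\#S_j}$. This embedding is isometric, and for any operators $A_s$ on $K_j$
\begin{equation}\label{MEAN}
\|[A_s]a-a'\|^2=\E_s\|A_sa-a'\|^2,\qquad a,a'\in K_j.
\end{equation}
Let $\HH$ be the completion of $\bigcup_jK_j$, and let $Q_j$ be the orthogonal projection of $\HH$ onto $K_j$. The space $\HH$ is separable and infinite-dimensional.

If $A$ is an operator on $K_j$, then $[A]$ extends $A$, has the same norm, and $[A]^*=[A^*]$. Repeating this extension, we obtain an operator $\widehat A$ on $\HH$. The map $A\mapsto\widehat A$ is an isometric $*$-homomorphism, not necessarily unital, and $K_j$ reduces $\widehat A$. By Lemma \ref{STEP}\,(i), the operators $\widehat n_j$ converge in norm to an operator $T$, and $\|T-\widehat n_j\|\le2\delta_j$. Condition (a) gives
\begin{equation}\label{LIMIT}
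\|T^{d_j}\|\le j^{-d_j},\qquad\|q(T)-\widehat{q(n_j)}\|\le1/j\quad(q\in\mathcal P_j).
\end{equation}
In particular, the spectral radius of $T$ is at most $1/j$ for every $j$. So $T$ is quasinilpotent.

\subsection{Invariant subspaces of the limit operator}

For $\lambda\in L$, consider the orthogonal projection on $K_{j+1}$ that equals $P^j_{I_j(\lambda,\theta)}$ in each slot $(i,\theta,\pm)$ and is zero on the orthogonal complement of the slots. Let $\Pi_j(\lambda)$ be its extension to $\HH$.

\begin{lemma}\label{FAMILY}
The projections $\Pi_j(\lambda)$ converge strongly to an orthogonal projection $\Pi(\lambda)$, and
\begin{equation}\label{RATE}
\|\Pi(\lambda)a-\Pi_j(\lambda)a\|\le4\delta_j\|a\|,\qquad a\in K_j.
\end{equation}
The subspaces $M_\lambda:=\Pi(\lambda)\HH$ have the following properties.
\begin{itemize}
\item[(i)] $M_\lambda\in\Lat T$, $M_0=\{0\}$ and $M_\top=\HH$.
\item[(ii)] The map $\lambda\mapsto\Pi(\lambda)$ is strongly continuous.
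\item[(iii)] $M_\lambda\subset M_\mu$ if and only if $\lambda\le\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Recall that the difference of two orthogonal projections has norm at most $1$. Let $a\in K_j$, $\theta'\in\Theta_{j+1}$ and $J=I_{j+1}(\lambda,\theta')$. By Lemma \ref{STEP}\,(ii), Lemma \ref{ROUND}\,(ii) and (\ref{MEAN}),
$$\|P^{j+1}_Ja-\Pi_j(\lambda)a\|\le\delta_j\|a\|+\|[P^j_{\varphi^j_s(J)}]a-\Pi_j(\lambda)a\|\le2\delta_j\|a\|.$$
Both $a$ and $\Pi_j(\lambda)a$ lie in $K_{j+1}$. So (\ref{MEAN}), with $j+1$ in place of $j$, gives $\|\Pi_{j+1}(\lambda)a-\Pi_j(\lambda)a\|\le2\delta_j\|a\|$. Summing these estimates, we obtain strong convergence and (\ref{RATE}). A strong limit of orthogonal projections is an orthogonal projection.

(i): The subspaces $G^j_J$ are $n_j$-invariant, so $(1-\Pi_j(\lambda))\widehat n_j\Pi_j(\lambda)=0$. In the limit, $(1-\Pi(\lambda))T\Pi(\lambda)=0$. The two equalities follow from (\ref{GRID}).

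(ii): By Lemma \ref{ROUND}\,(i), (\ref{MEAN}) and (\ref{RATE}), if $|\lambda-\mu|$ is small enough (depending on $j$), then $\|\Pi(\lambda)a-\Pi(\mu)a\|\le9\delta_j\|a\|$ for all $a\in K_j$. Since $j$ is arbitrary, continuity follows.

(iii): If $\lambda\le\mu$, then $\Pi_j(\lambda)\le\Pi_j(\mu)$ for all $j$, and so $M_\lambda\subset M_\mu$.

Let $\lambda\not\le\mu$. For large $j$ some coordinate of $\lambda-\mu$ exceeds $3\eps_j$. Then $|\lambda|>2\eps_j$, so there is $y\in I_j$ with $|y-\lambda|\le\eps_j$. For every $\theta\in\Theta_j$ we have $y\in I_j(\lambda,\theta)$ and $y\notin I_j(\mu,\theta)$. Take a unit vector $a\in G^j_y$. By (\ref{MEAN}) and (b), $\Pi_j(\lambda)a=a$ and $\|a-\Pi_j(\mu)a\|>8\delta_j$. Hence $\dist(a,M_\lambda)\le4\delta_j<\dist(a,M_\mu)$, and $M_\lambda\not\subset M_\mu$.
\end{proof}

\begin{lemma}\label{ALL}
Every closed $T$-invariant subspace is one of the $M_\lambda$.
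\end{lemma}

\begin{proof}
Let $M\in\Lat T$ be different from $\{0\}$ and $\HH$. It suffices to prove that for any unit vectors $\xi_1,\dots,\xi_m\in M$ and $\zeta_1,\dots,\zeta_m\in M^\perp$ there is $\lambda\in L$ with
\begin{equation}\label{GOAL}
\xi_p\in M_\lambda,\qquad\zeta_p\perp M_\lambda\qquad(1\le p\le m).
\end{equation}
Indeed, the set of such $\lambda$ is closed by Lemma \ref{FAMILY}\,(ii). Compactness of $L$ then gives a single $\lambda$ with $M\subset M_\lambda$ and $M^\perp\subset M_\lambda^\perp$.

Put
$$\rho_j^2:=\sum_{p=1}^m\left(\|\xi_p-Q_j\xi_p\|^2+\|\zeta_p-Q_j\zeta_p\|^2\right).$$
Fix $j\ge m$ with $\rho_j\le1/2$, and write $a_p:=Q_j\xi_p$, $b_p:=Q_j\zeta_p$.

\emph{Step 1: descent from a distant block.} Let $\xi\in M$ and $\zeta\in M^\perp$ be unit vectors, and let $N>j+1$. We have $\langle q(T)\xi,\zeta\rangle=0$ for every polynomial $q$, and $K_N$ reduces $\widehat{q(n_N)}$. So by (\ref{LIMIT})
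\begin{equation}\label{FAR}
\Psi_N(Q_N\xi,Q_N\zeta)\le1/N+\|\xi-Q_N\xi\|\,\|\zeta-Q_N\zeta\|\to0,\qquad N\to\infty.
\end{equation}

Next, for any $k$ and any $v,w\in K_{k+1}$,
\begin{equation}\label{DOWN}
\sum_{s\in S_k}\Phi_k(v_s,w_s)\le\Psi_{k+1}(v,w)+2\delta_k\|v\|\,\|w\|.
\end{equation}
To see this, choose $A_s\in\RR_k$ with $\|A_s\|\le1$ and $\langle A_sv_s,w_s\rangle=\Phi_k(v_s,w_s)$. The left side of (\ref{DOWN}) is then $\langle[A_s]v,w\rangle$. Take $q$ from Lemma \ref{STEP}\,(iii). The operator $q(n_{k+1})/(1+\delta_k)$ has norm at most $1$, so it is the value at $n_{k+1}$ of a polynomial from $\mathcal P_{k+1}$. It is within $2\delta_k$ of $[A_s]$, which proves (\ref{DOWN}).

Let $\mathbf S:=S_{N-1}\times\dots\times S_{j+1}$. For $v\in K_N$ and $\mathbf s\in\mathbf S$, let $v_{\mathbf s}\in K_{j+1}$ be obtained by taking successively the components indicated by $\mathbf s$. Then $\sum_{\mathbf s}\|v_{\mathbf s}\|^2\le\|v\|^2$, and the same is true at each intermediate level. Define $U_{\mathbf s}:\HH\to K_{j+1}$ by $U_{\mathbf s}u:=\sqrt{\#\mathbf S}\,(Q_Nu)_{\mathbf s}$. We have
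\begin{equation}\label{US}
U_{\mathbf s}a=a\quad(a\in K_{j+1}),\qquad\E_{\mathbf s}\|U_{\mathbf s}u\|^2\le\|u\|^2\quad(u\in\HH).
\end{equation}
Apply (\ref{DOWN}) for $k=j+1,\dots,N-1$, using $\Psi_k\le\Phi_k$ and the Cauchy--Schwarz inequality. This gives
\begin{align*}
\E_{\mathbf s}\Phi_{j+1}(U_{\mathbf s}\xi,U_{\mathbf s}\zeta)&=\sum_{\mathbf s}\Phi_{j+1}\bigl((Q_N\xi)_{\mathbf s},(Q_N\zeta)_{\mathbf s}\bigr)\\
&\le\Psi_N(Q_N\xi,Q_N\zeta)+4\delta_{j+1}.
\end{align*}
By (\ref{FAR}), we can fix $N$ so that the right side is at most $5\delta_{j+1}$ for all pairs $(\xi,\zeta)=(\xi_p,\zeta_{p'})$.

\emph{Step 2: choice of a slot.} Write $v_p:=U_{\mathbf s}\xi_p$ and $w_p:=U_{\mathbf s}\zeta_p$. By Step 1, (\ref{US}) and Markov's inequality, each of the inequalities
$$\sum_{p,p'}\Phi_{j+1}(v_p,w_{p'})\le15m^2\delta_{j+1},\qquad\sum_p\left(\|v_p-a_p\|^2+\|w_p-b_p\|^2\right)\le3\rho_j^2$$
fails for at most one third of all $\mathbf s$. Fix $\mathbf s$ for which both hold. Then $\|v_p-a_p\|$ and $\|w_p-b_p\|$ are at most $2\rho_j\le1$. Complete the two lists by zero vectors and apply condition (d) for $j+1$. We obtain $J\subset I_{j+1}$ such that, for all $p$,
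$$\|(1-P^{j+1}_J)a_p^-\|\le1/j+2\rho_j,\qquad\|P^{j+1}_Jb_p^+\|\le1/j+2\rho_j.$$

\emph{Step 3: return to the lattice.} Put $\beta_j:=1/j+2\rho_j+\delta_j$. The vector $a_p^-$ lies in $K_j^{S_j}$. Its components are $a_p/\sqrt{2\#\Sigma_j}$ in the slots $(\sigma,-)$ and zero in the others. The vector $b_p^+$ has the analogous form. So Lemma \ref{STEP}\,(ii) gives
$$\E_\sigma\sum_{p=1}^m\left(\|(1-P^j_{\varphi^j_\sigma(J)})a_p\|^2+\|P^j_{\varphi^j_\sigma(J)}b_p\|^2\right)\le4m\beta_j^2,$$
where $\sigma=(i,\theta)$. At least half of the indices $i$ have the property in Lemma \ref{ROUND}\,(iii). For one of these indices the mean of the last sum over $\theta$ is at most $8m\beta_j^2$. Let $\lambda_j\in L$ correspond to this index, so that $\varphi^j_{i,\theta}(J)=I_j(\lambda_j,\theta)$ for most $\theta$. By (\ref{MEAN}), each of the numbers $\|(1-\Pi_j(\lambda_j))a_p\|^2$ and $\|\Pi_j(\lambda_j)b_p\|^2$ is at most $8m\beta_j^2+\delta_j^2\le9m\beta_j^2$. Together with (\ref{RATE}), this gives
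$$\max_p\max\bigl\{\|(1-\Pi(\lambda_j))\xi_p\|,\ \|\Pi(\lambda_j)\zeta_p\|\bigr\}\le3\sqrt m\,\beta_j+4\delta_j+\rho_j.$$
The right side tends to zero as $j\to\infty$. By Lemma \ref{FAMILY}\,(ii), any limit point $\lambda$ of the sequence $(\lambda_j)$ satisfies (\ref{GOAL}).
\end{proof}

\begin{lemma}\label{CYCLIC}
The operator $T^*$ has a cyclic vector.
\end{lemma}

\begin{proof}
For $m\in\mathbb N$ let $O_m$ be the set of unit vectors $\zeta$ such that $\Pi(\lambda)\zeta\ne0$ for all $\lambda\in L$ with $|\lambda|\ge1/m$. These $\lambda$ form a compact set, so $O_m$ is open in the unit sphere by Lemma \ref{FAMILY}\,(ii).

If $2\eps_j<1/m$ and $|\lambda|\ge1/m$, then all the sets $I_j(\lambda,\theta)$ are nonempty. For a vector $b$ from condition (c), formula (\ref{MEAN}) gives $\|\Pi_j(\lambda)b\|>4\delta_j$. So $b\in O_m$ by (\ref{RATE}). Since this holds for all large $j$, the set $O_m$ is dense in the sphere.

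By Baire's theorem there is $\zeta\in\bigcap_mO_m$. The orthogonal complement of $\{T^{*k}\zeta\,|\,k\ge0\}$ is $T$-invariant and orthogonal to $\zeta$. By Lemma \ref{ALL} it can only be $M_0=\{0\}$.
\end{proof}

\section{Main results}

\subsection{The case of an arbitrary compact lattice}

\begin{theorem}\label{MAIN}
Let $L$ be a lattice with at least two elements, equipped with a compact topology. The following statements are equivalent.
\begin{itemize}
\item[(i)] The topology of $L$ is metrizable and its order is closed.
\item[(ii)] For some bounded operator $T$ on a separable Hilbert space there is a lattice isomorphism $L\to\Lat T$ that is a homeomorphism.
\item[(iii)] Statement (ii) holds with an operator $T$ on a separable infinite-dimensional Hilbert space that is quasinilpotent and has a cyclic adjoint.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(iii): Take the quasinilpotent operator $T$ constructed in \S\,1. By Lemmas \ref{FAMILY} and \ref{ALL}, the map $\lambda\mapsto M_\lambda$ is an order isomorphism of $L$ onto $\Lat T$, and hence a lattice isomorphism. As a continuous bijection of a compact space onto a Hausdorff space, it is a homeomorphism. The adjoint is cyclic by Lemma \ref{CYCLIC}.

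The implication (iii)$\Rightarrow$(ii) is trivial.

(ii)$\Rightarrow$(i): The strong topology on the orthogonal projections of a separable space is metrizable, and inequalities between projections are preserved under strong limits.
\end{proof}

A finite lattice is compact in the discrete topology. This gives

\begin{corollary}
Every finite lattice with at least two elements is isomorphic to $\Lat T$ for a quasinilpotent operator $T$ on $\ell^2$. In particular, this holds for the pentagon and for the five-element modular non-distributive lattice.
\end{corollary}

\begin{remark}
Here are some infinite lattices to which Theorem \ref{MAIN} applies.

1) The lattice of all subgroups of a nontrivial countable group $G$. It is a closed subset of $2^G$. The same applies to the ideals of a nonzero countable ring.

2) The lattice of all closed subsets of a nonempty compact metric space, with the Hausdorff metric and with $\emptyset$ as an isolated point.

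3) The lattice of closed invariant subspaces of $D_{0,g_0}$ in $H(\Omega)$, where $\Omega$ is simply connected and $g_0$ has no zeros. By \cite[Theorems 2 and 4]{IMM}, its elements other than $H(\Omega)$ are in order-preserving correspondence with the finite nonnegative divisors on $\overline{\mathbb C}\setminus\Omega$. The divisors of a given degree form a compact metrizable space, namely a symmetric power of $\overline{\mathbb C}\setminus\Omega$. Take the disjoint union of these spaces and add $H(\Omega)$ as the point at infinity. The order is closed in the resulting compact metrizable topology. So this lattice is also attained on Hilbert space.
\end{remark}

\begin{theorem}\label{SHIFT}
Let $\Omega$ be any domain in $\mathbb C$ with $0\in\Omega$, and let $g_0\in H(\Omega)$, $g_0(0)=1$. For every compact lattice $L$ there is a separable Hilbert space $\mathcal X$, continuously embedded in $H(\Omega)$, such that $D_{0,g_0}$ is a bounded quasinilpotent operator on $\mathcal X$ and its lattice of closed invariant subspaces in $\mathcal X$ is isomorphic to $L$.
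\end{theorem}

\begin{proof}
Let $T$ be an operator on $\HH$ as in Theorem \ref{MAIN}\,(iii), and let $\zeta$ be a cyclic vector of $T^*$. Since $T$ is quasinilpotent, $(1-zT)^{-1}$ is an entire function of $z$. So the formula
$$(F\xi)(z):=g_0(z)\langle(1-zT)^{-1}\xi,\zeta\rangle=g_0(z)\sum_{k\ge0}\langle\xi,T^{*k}\zeta\rangle z^k$$
defines a continuous linear map $F:\HH\to H(\Omega)$. It is injective because $\zeta$ is cyclic. The series shows that $D_{0,g_0}F=FT$. Put $\mathcal X:=F(\HH)$, with the norm $\|F\xi\|:=\|\xi\|$. On $\mathcal X$ the operator $D_{0,g_0}$ is unitarily equivalent to $T$.
\end{proof}

\subsection{The case of a chain}

When $\Lat T$ is a chain, compactness is not a restriction, and the answer is complete.

\begin{theorem}\label{CHAIN}
For a totally ordered set $L$ with at least two elements the following statements are equivalent.
\begin{itemize}
\item[(i)] $L$ is isomorphic to $\Lat T$ for a bounded operator $T$ on a separable Hilbert space.
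\item[(ii)] $L$ is order isomorphic to a closed subset of $[0,1]$.
\item[(iii)] $L$ is isomorphic to $\Lat T$ for a quasinilpotent operator $T$ on $\ell^2$.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii): This implication is well known. Let $(e_k)_{k\ge1}$ be an orthonormal basis. The function $\nu(M):=\sum_k2^{-k}\|P(M)e_k\|^2$ is strictly increasing on the chain $\Lat T$. Every point in the closure of its range is the limit of a monotone sequence $\nu(M_j)$. The projections $P(M_j)$ then converge strongly to the projection onto $\overline{\bigcup M_j}$ or onto $\bigcap M_j$, and this subspace is invariant. So the range of $\nu$ is closed.

(ii)$\Rightarrow$(iii): A closed subset of $[0,1]$ with at least two points is a compact lattice, and Theorem \ref{MAIN} applies.

The implication (iii)$\Rightarrow$(i) is trivial.
\end{proof}

Theorems \ref{SHIFT} and \ref{CHAIN} give

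\begin{corollary}
Let $\Omega$ and $g_0$ be as in Theorem \ref{SHIFT}. Consider all nonzero separable Hilbert spaces, continuously embedded in $H(\Omega)$, on which $D_{0,g_0}$ is bounded and unicellular. The order types of $\Lat D_{0,g_0}$ in these spaces are exactly the order types of the closed subsets of $[0,1]$ with at least two points.
\end{corollary}

\end{document}
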